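# The L² de Rham complex of Riemannian path space in all degrees: existence, exactness and uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elworthy and Li introduced Hilbert spaces $\mathcal H^q$ of $q$-vectors on the path space of a compact Riemannian manifold. They conjectured that certain natural $q$-vector fields take values in $\mathcal H^q$, and proved this for $q\le2$. We prove it for every $q$ and for the push-forward of every $L^r$ $q$-vector field on Wiener space, $r>1$. We then construct the $L^2$ de Rham complex in all degrees and show that it is exact, with spectral gap at least $1$. Finally, we prove that the weak and strong exterior derivatives coincide. In degree zero this gives Markov uniqueness for the Ornstein–Uhlenbeck operator on path space.

## 1. Introduction

### 1.1 Setting

Let $M$ be a compact connected Riemannian $n$-manifold without boundary. Let $\mathcal C$ be the space of continuous paths $\sigma:[0,T]\to M$ starting at $x_0$, with Brownian motion measure $\mu$.

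Let $X(x):\mathbb R^m\to T_xM$ be linear and smooth in $x$, with $XX^*=1$. We assume that the connection $\nabla_vV=X\,d(X^*V)(v)$ is the Levi-Civita connection. The orthogonal projection given by an isometric embedding is an example. The equation
$$dx_t=X(x_t)\circ dB_t$$
defines the Itô map $\mathcal I:\Omega\to\mathcal C$ on Wiener space, and $\mathcal I$ has law $\mu$. We write $\mathbb E_\sigma$ for expectation under the regular conditional law given $\mathcal I=\sigma$.

We identify the Cameron–Martin space with $H=L^2([0,T];\mathbb R^m)$. The norm on $\wedge^qH$ is normalised so that a wedge of orthonormal vectors has norm one. Other conventions change only numerical constants. Put $\mathbb W^q=L^2(\Omega;\wedge^qH)$. On these spaces $d$ is Shigekawa's closed exterior derivative [Sh], and $\delta$ is its adjoint.

A $q$-vector at $\sigma$ is identified with its continuous family of values $V_{t_1,\dots,t_q}\in T_{\sigma_{t_1}}M\otimes\dots\otimes T_{\sigma_{t_q}}M$. For $U\in L^r(\Omega;\wedge^qH)$ with $r>1$, define the push-forward
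$$(\pi U)_\sigma=\mathbb E_\sigma\big[\wedge^qT\mathcal I\,(U)\big].$$
The Elworthy–Li space $\mathcal H^q_\sigma$ is the image under this map of the *constant* fields $U\in\wedge^qH$, with the quotient Hilbert norm. The space $\mathcal H^1_\sigma$ is the Bismut tangent space with its damped norm, recalled in §7.

Let $\mathrm{Cyl}^q$ be the space of forms $\phi=\mathrm{ev}_{s_1,\dots,s_k}^*\alpha$, where $\alpha$ is a smooth $q$-form on some $M^k$. Put $\mathcal I^*\phi=\phi\circ\wedge^qT\mathcal I\in\mathbb W^q$. The chain rule gives $d\mathcal I^*\phi=\mathcal I^*d\phi$. The norm of $\phi$ in $(\mathcal H^q_\sigma)^*$ is
$$|\phi|_\sigma=|\mathbb E_\sigma\mathcal I^*\phi|. \tag{1}$$

Let $\mathbb L^q$ be the space of $L^2$ sections of $(\mathcal H^q)^*$. A countable family of cylindrical forms separates $q$-vectors, so it is total in each $(\mathcal H^q_\sigma)^*$. Since $\mathrm{Cyl}^q$ is a module over $\mathrm{Cyl}^0$, it is dense in $\mathbb L^q$.

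A $q$-vector field $V$ has divergence $\operatorname{div}V$ if $\int d\phi(V)\,d\mu=-\int\phi(\operatorname{div}V)\,d\mu$ for all $\phi\in\mathrm{Cyl}^{q-1}$.

### 1.2 Previous results

**Vector fields.** Elworthy and Li [EL2, Theorem 2.2] proved that $\pi U$ has a divergence when $U$ is a sufficiently regular wedge of adapted fields. They studied $U=h^1\wedge\dots\wedge h^q$ with $h^j(t)=\rho(t)X(x_t)^*T\xi_t(b^j)$, where $\xi$ is the stochastic flow, $b^j\in T_{x_0}M$ and $\rho$ is deterministic. They expected $\pi U$ to be a section of $\mathcal H^q$ for all $q$, and proved this for $q=2$ [EL2, §3.2]. Boundedness of $\pi$ for $q=1$ is in [EL1].

**The complex.** Closability of $d$ and the Hodge decomposition for one-forms are proved in [EL1, EL5]. The extension to two-forms, and the independence of $\mathcal H^q$ from $X$, were announced in [EL3, EL5]. I know of no construction in higher degrees.

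**Vanishing.** Elworthy and Yang [EYa] proved that the first $L^2$ cohomology vanishes and that the Laplacian on one-forms has a spectral gap. Vanishing in all degrees was known on flat Wiener space [Sh, Ya] and on path groups with a flat invariant connection [FF]. Léandre's stochastic cohomology [Le] is a different theory, without a Hodge Laplacian.

**Uniqueness.** Elworthy and Li [EL4] asked whether $f\circ\mathcal I\in\mathbb D^{1,2}$ implies that $f$ lies in the Sobolev closure of $\mathrm{Cyl}^0$. They proved this when $f\circ\mathcal I$ has two derivatives in $L^2$, and for equations without redundant noise. Using [Eb], they showed that the question is equivalent to Markov uniqueness. According to [EL3], the answer in the present setting was not known for any non-flat $M$. I know of no later solution.

### 1.3 New results

Constants may depend on $M$, $X$, $T$ and the degree.

**Theorem A.** For every $q\ge0$ and $1\le p<\infty$ there is $C_{p,q}$ such that, for almost every $\sigma$,
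$$\big(\mathbb E_\sigma|\mathcal I^*\phi|^p\big)^{1/p}\le C_{p,q}\,|\phi|_\sigma\qquad\text{for all }\phi\in\mathrm{Cyl}^q. \tag{2}$$
Moreover:

1. For $1<r<\infty$, $\pi$ maps $L^r(\Omega;\wedge^qH)$ boundedly into the $L^r$ sections of $\mathcal H^q$.
2. If $U\in\mathbb W^q\cap\operatorname{Dom}\delta$, then $\operatorname{div}\pi U=-\pi\delta U$, and this is an $L^2$ section of $\mathcal H^{q-1}$.
3. For almost every $\sigma$, the Hilbert space $\mathcal H^q_\sigma$ does not depend on the choice of $X$.

For $\rho\in L^2$, which is what makes the $h^j$ take values in $H$, parts 1 and 2 apply to the fields of [EL2]. This proves the conjecture made there.

**Theorem B.** For every $q$, the exterior derivative on $\mathrm{Cyl}^q$ defines a closable operator from $\mathbb L^q$ to $\mathbb L^{q+1}$. Its closure satisfies $\bar d\,\bar d=0$.

There are operators $K:\mathbb L^q\to\mathbb L^{q-1}$ preserving $\operatorname{Dom}\bar d$, with $\|K\|\le1$ and $K^2=0$, such that on $\operatorname{Dom}\bar d$
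$$\bar dK\phi+K\bar d\phi=\phi\quad(q\ge1),\qquad K\bar df=f-\int f\,d\mu\quad(q=0).$$

Consequently, for every $q\ge1$ the $L^2$ cohomology vanishes, and
$$\mathbb L^q=\operatorname{ran}\bar d\oplus\operatorname{ran}\bar d^{\,*},\qquad \Delta_q:=\bar d\,\bar d^{\,*}+\bar d^{\,*}\bar d\ \ge\ 1 .$$
For every $M$, the bottom of the spectrum of $\Delta_1$ is exactly $1$.

**Theorem C.** For every $q\ge0$, $\mathcal I^*$ extends to a bounded map $\mathbb L^q\to\mathbb W^q$, and
$$\phi\in\operatorname{Dom}\bar d\iff\mathcal I^*\phi\in\operatorname{Dom}d .$$
The fields $\pi U$, where $U$ has a finite chaos expansion, form a core for the divergence from $L^2$ sections of $\mathcal H^{q+1}$ to $L^2$ sections of $\mathcal H^q$.

**Theorem D.** Let $L=\operatorname{div}\nabla$ be the Ornstein–Uhlenbeck operator on $\mathrm{Cyl}^0$, for either the damped metric or the usual metric of [DR]. Then $L$ has exactly one self-adjoint extension in $L^2(\mu)$ that generates a sub-Markov semigroup.

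We do not claim essential self-adjointness.

**Sources of the method.** Conditional moment estimates in degree one go back to [AE, EL1]. The operator $K$ comes from Yang's flat Clark–Ocone formula [Ya], whose curved version in degree one is in [EYa]. Conditioned chaos expansions were used for the uniqueness problem in [EL4]. The main new steps are the induction on degree in §3 and the remainder estimate in §6.

## 2. Preliminaries

### 2.1 Redundant noise

Put $X_i=Xe_i$, $P=X^*X$ and $Q=1-P$. Thus $P$ and $Q$ are orthogonal projections of $\mathbb R^m$. When applied to a process at time $t$, they are evaluated at $x_t$. Differentiating $P^2=P$ gives $P\,dP\,P=0$, that is,
$$P\,dP=P\,dP\,Q. \tag{3}$$

Let $(\mathcal F_t)$ be the filtration of $B$ and $(\mathcal G_t)$ that of $x$. A bar over a random variable denotes conditional expectation given $\mathcal G=\mathcal G_T$.

We use the following results of [EYo, ELL], stated in this form in [EL4, §3.1]. There is a continuous $(\mathcal G_t)$-adapted process $O_t\in O(m)$ mapping $\ker X(x_0)$ onto $\ker X(x_t)$. The processes
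$$\tilde B=\int O^{-1}P\,dB,\qquad \beta=\int O^{-1}Q\,dB$$
are independent Brownian motions, and $\tilde B$ generates $(\mathcal G_t)$.

Let $/\!/_t$ be parallel transport along $x$, and identify $T_{x_0}M$ with $\mathbb R^n$. Then $v_t(h)=/\!/_t^{-1}T\mathcal I(h)_t$ solves the Itô equation
$$dv_t=A_0(t)v_t\,dt+\sum_{r\ge1}A_r(t)v_t\,d\beta^r_t+Y_t^*h(t)\,dt,\qquad v_0=0. \tag{4}$$
Here, for an orthonormal basis $(\epsilon_r)$ of $\ker X(x_0)$,
$$A_0=-\tfrac12/\!/^{-1}\mathrm{Ric}\,/\!/,\qquad A_rw=/\!/^{-1}(\nabla_{/\!/w}X)O\epsilon_r,\qquad Y_t=X(x_t)^*/\!/_t .$$
These coefficients are $(\mathcal G_t)$-adapted and bounded by deterministic constants. Each $Y_t$ is an isometry.

### 2.2 Forms on Wiener space

We identify $\wedge^qH$ isometrically with the $(\mathbb R^m)^{\otimes q}$-valued $L^2$ kernels on
$$\Sigma_q=\{T>t_1>\dots>t_q>0\}.$$
Let $H_t\subset H$ consist of the functions supported in $[0,t]$.

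For a square-integrable family $b^i_t\in\wedge^{q-1}H_t$, $1\le i\le m$, define $\Theta(b)\in\wedge^qH$ by
$$\Theta(b)(h_1,\dots,h_q)=\sum_{l}(-1)^{l-1}\int_0^T\sum_i h_l^i(t)\,b_t^i(h_1,\dots,\widehat{h_l},\dots,h_q)\,dt .$$
Its kernel on $\Sigma_q$ is $b_{t_1}(t_2,\dots,t_q)$. Hence $|\Theta(b)|^2=\int_0^T|b_t|^2dt$.

Let $\Pi_t$ be the orthogonal projection of $\mathbb W^q$ onto $L^2(\Omega,\mathcal F_t;\wedge^qH_t)$. It commutes with $d$. The projection $\Pi_0$ is the expectation in degree zero and vanishes in positive degree.

A process $u\in L^2([0,T];\mathbb R^m\otimes\mathbb W^q)$ is called *adapted* if $\Pi_tu_t=u_t$ for almost every $t$. We then write $u\cdot B=\sum_i\int_0^Tu_t^i\,dB_t^i$.

Throughout, $\|\cdot\|$ is the $L^2$ norm in all variables, and
$$\|\Phi\|_*=\|\bar\Phi\|\le\|\Phi\| .$$

**Lemma 1** (compare [Ya]). Every $\Phi\in\mathbb W^q$ has a unique orthogonal decomposition
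$$\Phi=\Pi_0\Phi+a\cdot B+\Theta(b),$$
with $a$ and $b$ adapted of degrees $q$ and $q-1$, and $b=0$ if $q=0$. We call $(a,b)$ the *components* of $\Phi$. They satisfy
$$\|\Phi\|_*^2=|\Pi_0\Phi|^2+\|Pa\|_*^2+\|b\|_*^2. \tag{5}$$
Further, $\Phi\in\operatorname{Dom}d$ if and only if $a$ and $b$ are square-integrable with values in $\operatorname{Dom}d$, taken with its graph norm. In that case
$$d\Phi=(da)\cdot B+\Theta(a-db). \tag{6}$$

*Proof.* For $q=0$ the decomposition is martingale representation. For $q\ge1$, apply martingale representation to the kernel, starting at its largest time:
$$\Phi(\mathbf t)=\mathbb E[\Phi(\mathbf t)\mid\mathcal F_{t_1}]+\int_{t_1}^Ta_s(\mathbf t)\,dB_s .$$
The first term is the kernel of $\Theta(b)$.

Since $dB=O\,d\tilde B+O\,d\beta$ and $\beta$ is independent of $\mathcal G$, we have $\overline{a\cdot B}=(P\bar a)\cdot B$, with $\bar a$ adapted. Also $\overline{\Theta(b)}=\Theta(\bar b)$. This gives (5).

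Give a $q$-form in the $j$-th chaos the weight $j+q$. The operator $d$ preserves weight and is the orthogonal direct sum of its restrictions to the weight spaces, each of which is bounded. Both $a\mapsto a\cdot B$ and $\Theta$ raise weight by one.

On each weight space, the Malliavin commutation formula $D_h(a\cdot B)=(D_ha)\cdot B+\int\langle h,a\rangle\,dt$ gives
$$d(a\cdot B)=(da)\cdot B+\Theta(a).$$
Antisymmetry gives $d\Theta(b)=-\Theta(db)$. Thus (6) holds on each weight space, and there $\|d\Phi\|^2=\|da\|^2+\|a-db\|^2$. Summing over weights proves the statement about domains. ∎

Define $K\Phi=b\cdot B$. The operator $K$ commutes with each $\Pi_t$, because $\Pi_t$ multiplies the components by $1_{[0,t]}$. By Lemma 1 it preserves $\operatorname{Dom}d$, and
$$K^2=0,\qquad \|K\Phi\|\le\|\Phi\|,\qquad \|K\Phi\|_*\le\|\Phi\|_*,\qquad dK+Kd=1-\Pi_0. \tag{7}$$
In particular $K$ is bounded for the graph norm of $d$.

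The weight decomposition also shows that forms with finite chaos expansion are a core for $\delta$.

## 3. Proof of Theorem A

Fix $\sigma$ outside a null set and work under $\mathbb E_\sigma$. Then $\beta$ is a Brownian motion, and (4) has deterministic coefficients, bounded uniformly in $\sigma$. In this section $\|\cdot\|_p$ is the $L^p$ norm for this conditional law.

Define $\psi^a_t\in H_t$ by $\langle\psi_t^a,h\rangle=v_t^a(h)$, for $1\le a\le n$. By (4), $\psi$ solves a linear equation in $H^n$ with the bounded forcing term $(1_{[0,t]}Ye_a)_a$. The Hilbert space Burkholder–Davis–Gundy (BDG) inequality and Gronwall's lemma give
$$\sup_t\|\psi_t\|_p\le C_p. \tag{8}$$

For $0\le s_1\le\dots\le s_k\le T$, put
$$\mathbf v_t(h)=\big(v_{t\wedge s_1}(h),\dots,v_{t\wedge s_k}(h)\big)\in\mathbb R^{nk}.$$
Let $\mathcal P^q$ be the class of random elements of $\wedge^qH$ of the form
$$\Phi(h_1,\dots,h_q)=\alpha\big(\mathbf v_T(h_1),\dots,\mathbf v_T(h_q)\big),$$
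where $k$ and the times are arbitrary and $\alpha\in\wedge^q(\mathbb R^{nk})^*$ is deterministic. With $\sigma$ fixed, $\mathcal I^*\phi\in\mathcal P^q$ for every $\phi\in\mathrm{Cyl}^q$. By (1), it is therefore enough to prove
$$\|\Phi\|_p\le C_{p,q}\,|\mathbb E_\sigma\Phi|\qquad(\Phi\in\mathcal P^q,\ 2\le p<\infty), \tag{9}$$
with a constant independent of $k$, the times and $\sigma$.

We use induction on $q$, for all $p$ simultaneously. The case $q=0$ is trivial.

**A representation of $\Phi$.** Let $q\ge1$. Define $j_t:\mathbb R^n\to\mathbb R^{nk}$ by $j_tw=(1_{t\le s_l}w)_{l\le k}$. Let $\mathrm{pr}$ be the projection onto the last factor, and put $\mathbf A_r=j_tA_r(t)\,\mathrm{pr}$. Then $d\mathbf v_t=j_t\,dv_t$ and $j_tA_rv_t=\mathbf A_r\mathbf v_t$.

Define a deterministic endomorphism of $\wedge^q\mathbb R^{nk}$ by
$$
\begin{aligned}
\Gamma_t(w_1\wedge\dots\wedge w_q)={}&\sum_i w_1\wedge\dots\wedge\mathbf A_0w_i\wedge\dots\wedge w_q\\
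&+\sum_{r\ge1}\sum_{i<l}w_1\wedge\dots\wedge\mathbf A_rw_i\wedge\dots\wedge\mathbf A_rw_l\wedge\dots\wedge w_q .
\end{aligned}
$$
Solve the linear ordinary differential equation $\dot\alpha_t=-\alpha_t\circ\Gamma_t$ with $\alpha_T=\alpha$, and put
$$N_t^a(h_2,\dots,h_q)=\alpha_t\big(j_te_a,\mathbf v_t(h_2),\dots,\mathbf v_t(h_q)\big).$$
Then $N^a_t$ takes values in $\wedge^{q-1}H_t$. It belongs to $\mathcal P^{q-1}$, with times $t\wedge s_l$.

Apply Itô's formula to $\alpha_t(\mathbf v_t(h_1),\dots,\mathbf v_t(h_q))$, which vanishes at $t=0$. The $A_0$ terms and the quadratic covariations cancel against $\dot\alpha_t$. The remaining terms give
$$\Phi=\Theta(YN)+\sum_{a}\sum_{r\ge1}\int_0^T(A_r(t)\psi_t)^a\wedge N_t^a\,d\beta_t^r. \tag{10}$$
The stochastic integral has mean zero and $Y_t$ is a deterministic isometry. Therefore
$$|\mathbb E_\sigma\Phi|^2=\sum_a\int_0^T|\mathbb E_\sigma N_t^a|^2\,dt. \tag{11}$$

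**The induction step.** Apply BDG and Minkowski's inequality to (10), and then Hölder's inequality and (8):
$$\|\Phi\|_p^2\le C\sum_a\int_0^T\Big(\|N_t^a\|_p^2+\|\psi_t\|_{2p}^2\|N^a_t\|_{2p}^2\Big)dt\le C'\sum_a\int_0^T\|N_t^a\|_{2p}^2\,dt .$$
The constant $C'$ does not depend on $k$, the times or $\sigma$. By induction, $\|N_t^a\|_{2p}\le C_{2p,q-1}|\mathbb E_\sigma N_t^a|$. Together with (11), this proves (9), and hence (2).

**Part 1.** Cylindrical forms separate $q$-vectors. So (1) and the Riesz representation theorem show that, for a $q$-vector $V$ at $\sigma$,
$$V\in\mathcal H^q_\sigma\text{ with }|V|\le c\iff|\phi(V)|\le c\,|\phi|_\sigma\text{ for all }\phi\in\mathrm{Cyl}^q. \tag{12}$$
Let $p$ be conjugate to $r$. By (2),
$$|\phi((\pi U)_\sigma)|=|\mathbb E_\sigma\langle\mathcal I^*\phi,U\rangle|\le C_{p,q}|\phi|_\sigma\big(\mathbb E_\sigma|U|^r\big)^{1/r}.$$
Now apply (12) and integrate in $\sigma$.

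**Part 2.** For cylindrical $\phi$,
$$\int d\phi(\pi U)\,d\mu=\mathbb E\langle d\mathcal I^*\phi,U\rangle=\mathbb E\langle\mathcal I^*\phi,\delta U\rangle=\int\phi(\pi\delta U)\,d\mu .$$
Part 1 applies to $\delta U$.

**Part 3.** The operator $\Gamma_t$ involves the coefficients of (4) only through $A_0$ and $\sum_{r\ge1}A_rw\wedge A_rw'$. By (3), $\nabla_vX=X\,dP(v)$ vanishes on the range of $P$. So the second expression is $\sum_i\nabla_wX_i\wedge\nabla_{w'}X_i$, read in the parallel frame. This is determined by the curvature tensor, by the Gauss equation for a projected connection:
$$\mathrm{Rm}(w,w')=\nabla_wX(\nabla_{w'}X)^*-\nabla_{w'}X(\nabla_wX)^* .$$
Thus $\alpha_t$ does not depend on $X$. By (11) and induction on $q$, neither does $|\mathbb E_\sigma\Phi|$ for given $\alpha$ and times. Now (1) and (12) prove part 3. ∎

## 4. The pulled-back complex

Call an element of $\mathcal I^*\mathrm{Cyl}^q$ *cylindrical*. Define:

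- $\mathcal E^q$, the closure of $\mathcal I^*\mathrm{Cyl}^q$ in $\mathbb W^q$;
- $\mathcal S^q$, its closure in the graph norm of $d$;
- $\mathcal D^q=\mathcal E^q\cap\operatorname{Dom}d$.

The last two are Hilbert spaces in the graph norm, and $\mathcal S^q\subset\mathcal D^q$. Since $d$ preserves cylindrical forms and $d^2=0$, we have $d\mathcal S^q\subset\mathcal S^{q+1}$.

By (2),
$$\|\Phi\|_*\le\|\Phi\|\le C_{2,q}\|\Phi\|_*\qquad(\Phi\in\mathcal E^q). \tag{13}$$
Hence $\mathcal I^*$ extends to a unitary map from $\mathbb L^q$ onto $(\mathcal E^q,\|\cdot\|_*)$.

Since $d\mathcal I^*=\mathcal I^*d$ on $\mathrm{Cyl}^q$ and $d$ is closed on Wiener space, the exterior derivative on path space is well defined on equivalence classes and is closable. Its closure $\bar d$ corresponds to $d|_{\mathcal S^q}$, so $\bar d\,\bar d=0$. This proves the first assertions of Theorem B.

**Lemma 2 (products).** Let $\Psi$ be cylindrical of degree $l$.

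1. The map $\Phi\mapsto\Psi\wedge\Phi$ is bounded from $\mathcal E^q$ to $\mathcal E^{q+l}$, and from $\mathcal S^q$ to $\mathcal S^{q+l}$.
2. Let $F=f(x_t)$ with $f\in C^\infty(M)$. For $\Psi=F$ or $\Psi=dF$, these bounds are uniform in $t$. Multiplication by $F$ preserves $\mathcal D^q$, and $d(F\Phi)=F\,d\Phi+dF\wedge\Phi$.

*Proof.* By (8), $\mathbb E_\sigma|\Psi|^4$ is bounded in $\sigma$. In the two special cases the bound is uniform in $t$. For cylindrical $\Phi$, (2) gives
$$\mathbb E_\sigma|\Psi\wedge\Phi|^2\le C\,(\mathbb E_\sigma|\Psi|^4)^{1/2}(\mathbb E_\sigma|\Phi|^4)^{1/2}\le C'\,|\mathbb E_\sigma\Phi|^2 .$$
Integration and density give the statement for $\mathcal E$. The Leibniz rule for cylindrical forms then gives it for $\mathcal S$.

Let $\Phi\in\mathcal D^q$, and let $U$ have finite chaos expansion. Then $FU\in\operatorname{Dom}\delta$ and $\delta(FU)=F\delta U-\iota_{dF}U$. Therefore
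$$\mathbb E\langle F\Phi,\delta U\rangle=\mathbb E\langle F\,d\Phi+dF\wedge\Phi,U\rangle .$$
The form on the right is in $L^2$ by part 1, and such $U$ are a core for $\delta$. ∎

**Lemma 3 (components).**

1. Each $\Pi_t$ preserves cylindrical forms. It therefore preserves $\mathcal E^q$, $\mathcal S^q$ and $\mathcal D^q$.
2. If $\Phi$ is cylindrical, its components $a^i_t,b^i_t$ are cylindrical for almost every $t$.
3. If $\Phi\in\mathcal E^q$, then for almost every $t$,
$$a^i_t\in\mathcal E^q,\qquad b_t^i\in\mathcal E^{q-1},\qquad Qb=0,\qquad Qa=Q\,dP\wedge b .$$

Here and below $dP$ is the matrix of one-forms $d(P(x_t))$ on Wiener space.

*Proof.* Let $\Phi=\mathcal I^*\mathrm{ev}^*_{s_1,\dots,s_k}\alpha$, and let $s_1,\dots,s_j$ be the times that are at most $t$. Write $\xi_{t,s}$ for the flow from time $t$ to time $s$. Define a random map $\Xi_t:M^{j+1}\to M^k$ by
$$\Xi_t(y_1,\dots,y_j,y)=\big(y_1,\dots,y_j,\xi_{t,s_{j+1}}(y),\dots,\xi_{t,s_k}(y)\big).$$
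It is independent of $\mathcal F_t$. All spatial derivatives of the flow have uniform moments of every order [Ku], so $\alpha_t=\mathbb E\,\Xi_t^*\alpha$ is a smooth form.

Bismut's formula reads
$$T\mathcal I(h)_s=\int_0^sT\xi_{r,s}X(x_r)h(r)\,dr .$$
For $h\in H_t$ and $s\ge t$, it gives $T\mathcal I(h)_s=T\xi_{t,s}T\mathcal I(h)_t$. By independence,
$$\Pi_t\Phi=\mathcal I^*\mathrm{ev}^*_{s_1,\dots,s_j,t}\,\alpha_t .$$
This proves part 1.

Now let $t\notin\{s_1,\dots,s_k\}$, and freeze the first variable of the kernel of $\Phi$ at time $t$ and index $i$. By Bismut's formula, this inserts the vector $T\Xi_t(0,\dots,0,X_i(x_t))$ into $\alpha$. Restricting the other variables to $[0,t]$ and conditioning on $\mathcal F_t$ gives
$$b_t^i=\mathcal I^*\mathrm{ev}^*_{s_1,\dots,s_j,t}\,(\iota_{X_i}\alpha_t),$$
where $X_i$ acts in the last factor. So $b^i_t$ is cylindrical. Also $Qb=0$, because $XQ=0$.

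Apply this to the cylindrical form $d\Phi$. By (6), $a-db$ is cylindrical and $Q(a-db)=0$. Hence $a$ is cylindrical, and
$$Qa=Q\,d(Pb)=Q\,dP\wedge b .$$
This proves part 2, and part 3 for cylindrical forms. Part 3 passes to $L^2$ limits by Lemmas 1 and 2. ∎

For $\mathcal Y=\mathcal E^q$, $\mathcal S^q$ or $\mathcal D^q$, let $\mathcal A_1(\mathcal Y)$ be the space of adapted elements of $L^2([0,T];\mathbb R^m\otimes\mathcal Y)$. Define
$$Ju=(Pu)\cdot B .$$

**Lemma 4 (integrals).** In each of the three cases, $J$ maps $\mathcal A_1(\mathcal Y)$ boundedly into $\mathcal Y$. There is $\kappa=\kappa_q$ such that, for $u\in\mathcal A_1(\mathcal D^q)$,
$$\|Ju\|_*^2=\|u\|_*^2-\|Qu\|_*^2, \tag{14}$$
$$\|dJu\|_*^2\le\|u\|_*^2+\big(\|du\|_*+\kappa\|Qu\|_*\big)^2. \tag{15}$$

*Proof.* The map $J$ is an $L^2$ contraction, and (14) follows from (5). For $u\in\mathcal A_1(\mathcal D^q)$, Lemmas 1 and 2 give $Ju\in\operatorname{Dom}d$ and
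$$dJu=(P\,du+dP\wedge u)\cdot B+\Theta(Pu).$$
So $J$ is bounded for the graph norms. By (5) and (3),
$$\|dJu\|_*^2=\|Pu\|_*^2+\|P\,du+P\,dP\wedge Qu\|_*^2 .$$
The entries of $Qu$ lie in $\mathcal E^q$. Lemma 2 and (13) therefore give $\|P\,dP\wedge Qu\|_*\le\kappa\|Qu\|_*$. This proves (15).

It remains to show $Ju\in\mathcal Y$. The case $\mathcal D^q$ follows from the case $\mathcal E^q$, so let $\mathcal Y$ be $\mathcal E^q$ or $\mathcal S^q$.

On each interval of a uniform partition, replace $u$ by its average over the preceding interval, using zero on the first. These adapted step processes converge to $u$. By Lemma 3(1), their values can be approximated by cylindrical forms without losing adaptedness. So we may assume $u=1_{(r,s]}\Psi e_i$, with $\Psi=\Pi_r\Psi$ cylindrical. Then
$$Ju=\Psi Z,\qquad Z=\sum_j\int_r^sP_{ij}(x_t)\,dB^j_t .$$
By Lemma 2 it suffices to prove $Z\in\mathcal S^0$.

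Let $f,g\in C^\infty(M)$. The map $t\mapsto f(x_t)$ is continuous into $\mathbb D^{1,p}$ for every finite $p$. Hence
$$m^f_t=f(x_t)-f(x_0)-\tfrac12\int_0^t\Delta_M f(x_{t'})\,dt'=\sum_j\int_0^t(X_jf)(x_{t'})\,dB^j_{t'}$$
belongs to $\mathcal S^0$. So do the Riemann sums $\sum_lg(x_{t_l})(m^f_{t_{l+1}}-m^f_{t_l})$ over partitions of $[r,s]$.

Written as Itô integrals, these sums have integrands converging in $L^2([r,s];\mathbb D^{1,2})$. By Lemma 1, their limit $\sum_j\int_r^s(gX_jf)(x_t)\,dB_t^j$ lies in $\mathcal S^0$.

Finally, the one-form $\langle X_i,\cdot\rangle$ on $M$ is a finite sum $\sum_lg_l\,df_l$. Thus $P_{ij}=\sum_lg_lX_jf_l$, and $Z\in\mathcal S^0$. ∎

## 5. Proof of Theorem B

Let $\Phi\in\mathcal E^q$ have components $(a,b)$. Since $Qb=0$, we have $K\Phi=Jb$. Lemmas 3 and 4 give $K\Phi\in\mathcal E^{q-1}$.

If $\Phi$ is cylindrical, Lemmas 1 and 3 give $b\in\mathcal A_1(\mathcal S^{q-1})$, so $K\Phi\in\mathcal S^{q-1}$. Since $K$ is bounded in the graph norm, we obtain
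$$K\mathcal E^q\subset\mathcal E^{q-1},\qquad K\mathcal S^q\subset\mathcal S^{q-1},\qquad K\mathcal D^q\subset\mathcal D^{q-1}. \tag{16}$$

Transport $K$ to $\mathbb L^q$ by $\mathcal I^*$. Its asserted properties follow from (7).

For $q\ge1$, the homotopy formula gives $\ker\bar d=\operatorname{ran}\bar d$ in $\mathbb L^q$. So $\bar d$ has closed range in every degree, and therefore so does $\bar d^{\,*}$. The Hodge decomposition follows.

As for any Hilbert complex [BL], $\Delta_q$ is self-adjoint, with quadratic form $\|\bar d\phi\|^2+\|\bar d^{\,*}\phi\|^2$. The contraction $K$ vanishes on the closure of its range, and $K^*$ vanishes on the orthogonal complement of that range. Hence
$$\|K\phi\|^2+\|K^*\phi\|^2\le\|\phi\|^2 .$$
For $q\ge1$ and $\phi$ in the form domain, it follows that
$$\|\phi\|^2=\langle K\phi,\bar d^{\,*}\phi\rangle+\langle\bar d\phi,K^*\phi\rangle\le\|\phi\|\big(\|\bar d^{\,*}\phi\|^2+\|\bar d\phi\|^2\big)^{1/2}.$$
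Thus $\Delta_q\ge1$. Likewise $\Delta_0\ge1$ on functions of mean zero.

For sharpness, take a unit vector $e$ with $Q(x_0)e=0$, and put $u=1_{[0,\varepsilon]}e$. Then $\|Qu\|^2=o(\varepsilon)$ as $\varepsilon\to0$. The function $F=Ju\in\mathcal S^0$ has mean zero. By (14) and (15),
$$\|F\|_*^2=\varepsilon-o(\varepsilon),\qquad \|dF\|_*^2\le\varepsilon+o(\varepsilon).$$
So $1$ lies in the spectrum of $\Delta_0=\bar d^{\,*}\bar d$. It therefore lies in the spectrum of $\bar d\,\bar d^{\,*}$ on exact one-forms, and hence in that of $\Delta_1$. ∎

## 6. Proof of Theorem C

We must show that $\mathcal D^q=\mathcal S^q$. We shall expand a form in iterated $J$-integrals and control the remainder.

For $N\ge1$, let $\mathcal A_N(\mathcal Y)$ be the space of
$$u\in L^2\big(\Sigma_N;(\mathbb R^m)^{\otimes N}\otimes\mathcal Y\big)\quad\text{with}\quad \Pi_{t_N}u(t_1,\dots,t_N)=u(t_1,\dots,t_N)\ \text{ a.e.}$$
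Put $\mathcal A_0(\mathcal Y)=\mathcal Y$.

Apply $J$ in the last index and the last variable $t_N\in(0,t_{N-1})$, where $t_0=T$. This defines a bounded map $J:\mathcal A_N(\mathcal Y)\to\mathcal A_{N-1}(\mathcal Y)$. Integration over the other variables, with Minkowski's inequality, shows that (14) and (15) still hold with the same $\kappa$. In them, $Q=Q(x_{t_N})$ acts on the last index.

The next estimate grows like $\sqrt N$ rather than $N$. The reason is that the error term in (15) is controlled by the loss of norm in (14).

**Lemma 5.** For $u\in\mathcal A_N(\mathcal D^q)$,
$$\|dJ^Nu\|_*\le\|du\|_*+(1+\kappa)\sqrt N\,\|u\|_* .$$

*Proof.* Put $z=\|u\|_*$, $w_k=\|dJ^ku\|_*$ and, for $k<N$, $y_k=\|QJ^ku\|_*$. The identities (14) telescope to give
$$\sum_{k<N}y_k^2\le z^2 .$$
They also give $\|J^ku\|_*\le z$, so (15) yields
$$w_{k+1}\le\big(z^2+(w_k+\kappa y_k)^2\big)^{1/2}.$$
For $s,s'\ge0$ we have $(z^2+(s+s')^2)^{1/2}\le(z^2+s^2)^{1/2}+s'$. By induction,
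$$w_N\le(w_0^2+Nz^2)^{1/2}+\kappa\sum_{k<N}y_k .$$
By Cauchy–Schwarz, the last sum is at most $\sqrt N z$. ∎

We now prove $\mathcal D^q=\mathcal S^q$ by induction on $q$. For $q=0$ there is no induction hypothesis. For $q\ge1$, assume $\mathcal D^{q-1}=\mathcal S^{q-1}$.

**One step of the expansion.** Put $R=\Pi_0+dK$. We claim that $R$ maps $\mathcal D^q$ boundedly into $\mathcal S^q$. For $q=0$, $R$ is the expectation. For $q\ge1$, (16) and the induction hypothesis give $K\mathcal D^q\subset\mathcal S^{q-1}$, and we know $d\mathcal S^{q-1}\subset\mathcal S^q$. Boundedness follows from (7).

Let $\Phi\in\mathcal D^q$ have components $(a,b)$, and put $c=a-db$. By (6) and (7),
$$c\cdot B=Kd\Phi=\Phi-R\Phi\in\mathcal E^q .$$
This form has components $(c,0)$. Lemma 3(3) therefore shows that $c_t^i\in\mathcal E^q$ and $Qc=0$. Lemma 1 shows that $c_t^i\in\operatorname{Dom}d$, with $dc=da$ square-integrable.

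Thus $\Lambda\Phi:=c$ belongs to $\mathcal A_1(\mathcal D^q)$. We have $c\cdot B=Jc$, and $d\Phi=(dc)\cdot B+\Theta(c)$. Consequently
$$\Phi=R\Phi+J\Lambda\Phi,\qquad \|d\Phi\|^2=\|\Lambda\Phi\|^2+\|d\Lambda\Phi\|^2. \tag{17}$$

**Iteration.** If $\Pi_s\Phi=\Phi$, then $\Pi_sR\Phi=R\Phi$, and $(\Lambda\Phi)_t=0$ for $t>s$. Acting pointwise in the time variables, $R$ and $\Lambda$ therefore define bounded maps
$$R:\mathcal A_k(\mathcal D^q)\to\mathcal A_k(\mathcal S^q),\qquad \Lambda:\mathcal A_k(\mathcal D^q)\to\mathcal A_{k+1}(\mathcal D^q).$$
These maps satisfy (17). Put $c_k=\Lambda^k\Phi$. Iterating (17) gives
$$\Phi=\Phi_N+J^Nc_N,\qquad \Phi_N:=\sum_{k<N}J^kRc_k,$$
and
$$\sum_{k=1}^N\|c_k\|^2+\|dc_N\|^2=\|d\Phi\|^2. \tag{18}$$
By Lemma 4, $\Phi_N\in\mathcal S^q$.

**Passage to the limit.** By (18), $\sum_k\|c_k\|^2<\infty$. Hence
$$\|\Phi-\Phi_N\|\le\|c_N\|\to0 .$$
Since the harmonic series diverges, we also have $N\|c_N\|^2\to0$ along a subsequence.

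The form $d\Phi_N$ lies in $\mathcal E^{q+1}$. So (13), Lemma 5 and (18) give
$$\|d\Phi_N\|\le C_{2,q+1}\|d\Phi_N\|_*\le C_{2,q+1}\Big(2\|d\Phi\|+(1+\kappa)\sqrt N\,\|c_N\|\Big).$$
Along the subsequence, $\Phi_N$ is therefore bounded in the Hilbert space $\mathcal S^q$. A further subsequence converges weakly in $\mathcal S^q$, and its limit must be $\Phi$. Thus $\Phi\in\mathcal S^q$, which completes the induction.

**The core.** Let $\operatorname{div}_0$ be the restriction of the divergence to the fields $\pi U$, where $U\in\mathbb W^{q+1}$ has finite chaos expansion. The map $\pi$ is the transpose of the bounded injective map $\mathcal I^*$, so $\operatorname{div}_0$ is densely defined.

Suppose $\phi\in\operatorname{Dom}\operatorname{div}_0^*$. By Theorem A,
$$|\mathbb E\langle\mathcal I^*\phi,\delta U\rangle|\le C\|U\|$$
for all such $U$. Hence $\mathcal I^*\phi\in\operatorname{Dom}d$, and so $\phi\in\operatorname{Dom}\bar d$. It follows that $\operatorname{div}_0^*=-\bar d$. Taking adjoints shows that the closure of $\operatorname{div}_0$ is the full divergence. ∎

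## 7. Proof of Theorem D

We identify functions on $\mathcal C$ with $\mathcal G$-measurable functions on $\Omega$. Theorem C says that
$$\mathcal S^0=\{f\in\mathbb D^{1,2}:f\text{ is }\mathcal G\text{-measurable}\}. \tag{19}$$

Let $W_t$ be damped parallel transport, defined by $\frac{D}{dt}W_t=-\frac12\mathrm{Ric}\,W_t$ and $W_0=1$. Let $\tau_t$ be either $/\!/_t$ or $W_t$. For $V\in\mathcal H^1$ put
$$V_t'=\tau_t\frac d{dt}(\tau_t^{-1}V_t),\qquad |V|_\tau^2=\int_0^T|V'_t|^2dt .$$
These are the usual and the damped metrics. They are uniformly equivalent. By (4), the damped one is the norm of $\mathcal H^1$. In this section $\nabla$ is the gradient for the chosen metric.

Suppose $V$ is an $L^2$ section of $\mathcal H^1$ adapted to $(\mathcal G_t)$. By (4), $V=\pi U$ for the adapted process $U_t=X(x_t)^*W_t\frac d{dt}(W_t^{-1}V_t)$. Theorem A gives $\operatorname{div}V=-U\cdot B$, so
$$\|\operatorname{div}V\|\le C\|V\|. \tag{20}$$

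If $V$ is also bounded and $g\in\mathcal S^0$, then
$$\operatorname{div}(gV)=g\operatorname{div}V+\bar dg(V). \tag{21}$$
Indeed, this holds for cylindrical $g$. If cylindrical $g_j$ converge to $g$ in $\mathcal S^0$, then $g_jV\to gV$ in $L^2$, and their divergences converge in $L^1$.

### Step 1: test fields

For $e\in\mathbb R^n$, define a bounded adapted field $V^{t,e}$ by $(V^{t,e})'_s=1_{s\le t}(\tau_s^{-1})^*e$. It satisfies $\langle V^{t,e},V\rangle_\tau=\langle e,\tau_t^{-1}V_t\rangle$. Hence, for $u=F(x_{s_1},\dots,x_{s_k})$,
$$\nabla u=\sum_{l,a}d_lF(\tau_{s_l}e_a)\,V^{s_l,e_a}, \tag{22}$$
where $d_l$ is the differential in the $l$-th variable. Conversely, if $(f_l)$ are the coordinates of an isometric embedding of $M$, then
$$V^{t,e}=\sum_l\big\langle e,\tau_t^{-1}\operatorname{grad}f_l(x_t)\big\rangle\,\nabla\big(f_l(x_t)\big). \tag{23}$$

The pair $(x_t,\tau_t)$ solves a smooth stochastic differential equation on the frame bundle and stays in a fixed compact set. The scalar coefficients in (22) and (23) are therefore bounded, $\mathcal G$-measurable and in $\mathbb D^{1,2}$. By (19) they lie in $\mathcal S^0$.

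In particular, (20)–(22) show that $L$ maps $\mathrm{Cyl}^0$ into $L^2$. Its Friedrichs extension has form domain $\mathcal S^0$ and is Markovian by the chain rule.

Let $\mathcal V_0$ be the span of the fields $g\nabla u$ with $g,u\in\mathrm{Cyl}^0$. Let $\mathcal V$ be its closure in the norm
$$\|V\|_{L^2}+\|\operatorname{div}V\|_{L^1}.$$
This space is a module over $\mathrm{Cyl}^0$. The approximation used for (21) gives:

$(\dagger)$ If $V\in\mathcal V$ is bounded, $\operatorname{div}V\in L^2$ and $g\in\mathcal S^0$, then $gV\in\mathcal V$.

By (23), $V^{t,e}\in\mathcal V$. The fields $g(V^{t,e}-V^{s,e})$, with $s<t$ and $g$ cylindrical and $\mathcal G_s$-measurable, span a dense subspace of the adapted $L^2$ fields. By (20), every adapted $L^2$ field belongs to $\mathcal V$.

Now take $\ell,h\in H$, and put $\varepsilon_\ell=\exp(\ell\cdot B-\frac12|\ell|^2)$. Factor $\varepsilon_\ell=g\varepsilon'$, where
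$$g=\exp\big((P\ell)\cdot B-\tfrac12|P\ell|^2\big),\qquad \varepsilon'=\exp\big((Q\ell)\cdot B-\tfrac12|Q\ell|^2\big).$$
By (19), $g\in\mathcal S^0$.

Conditionally on $\mathcal G$, Girsanov's theorem shows that the density $\varepsilon'$ gives $\beta^r$ the drift $\gamma_r(t)=\langle\ell(t),O_t\epsilon_r\rangle$. By (4), $w_t=\overline{\varepsilon'v_t(h)}$ solves
$$\dot w=\Big(A_0+\sum_{r\ge1}\gamma_rA_r\Big)w+Y^*h,\qquad w_0=0 .$$
By Gronwall's lemma, $/\!/w$ is a bounded adapted section of $\mathcal H^1$. So $(\dagger)$ gives
$$\pi(\varepsilon_\ell h)=g\,/\!/w\in\mathcal V. \tag{24}$$

### Step 2: an arbitrary Markov extension

This step is a version of the maximality argument for weak Sobolev spaces in [Eb].

Let a self-adjoint extension of $L$ generate a sub-Markov semigroup $S_t$, with Dirichlet form $\mathfrak e$. Since $L1=0$, we have $S_t1=1$. As $\mathcal C$ is Polish, there are symmetric probability measures $\nu_t$ on $\mathcal C^2$ such that
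$$\int u(\sigma)v(\sigma')\,d\nu_t=\langle u,S_tv\rangle$$
for bounded $u,v$. Write $\partial u=u(\sigma')-u(\sigma)$.

Take a bounded $f\in\operatorname{Dom}\mathfrak e$ and a field $V=\sum_lg_l\nabla u_l\in\mathcal V_0$. Put $\omega=\sum_lg_l(\sigma)\,\partial u_l$. The spectral theorem gives
$$\frac1{2t}\int(\partial f)^2d\nu_t\le\mathfrak e(f,f).$$

On $\mathrm{Cyl}^0$ we have $L(uv)=uLv+vLu+2\langle\nabla u,\nabla v\rangle_\tau$, and $(S_tu-u)/t\to Lu$ in $L^2$. Expanding the products and letting $t\downarrow0$ gives
$$\frac1{2t}\int\omega^2d\nu_t\to\frac12\sum_{l,j}\big\langle g_lg_j,\ L(u_lu_j)-u_lLu_j-u_jLu_l\big\rangle=\|V\|^2,$$
$$\frac1{2t}\int\partial f\;\omega\,d\nu_t\to\frac12\sum_l\big\langle f,\ u_lLg_l-L(g_lu_l)-g_lLu_l\big\rangle=-\langle f,\operatorname{div}V\rangle .$$
By Cauchy–Schwarz,
$$|\langle f,\operatorname{div}V\rangle|\le\mathfrak e(f,f)^{1/2}\|V\| .$$

Since $f$ is bounded, this inequality extends to all $V\in\mathcal V$. By (24) and Theorem A,
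$$|\mathbb E[f\,\delta U]|\le C\,\mathfrak e(f,f)^{1/2}\|U\|$$
for $U$ in the span of the fields $\varepsilon_\ell h$. This span is dense in $\mathbb D^{1,2}(H)$, so it is a core for $\delta$. Thus $f\in\mathbb D^{1,2}$, and (19) gives $f\in\mathcal S^0$.

On $\mathrm{Cyl}^0$ we have $\mathfrak e(u,u)=\|\nabla u\|^2$. So $\mathcal S^0$ is a closed subspace of $\operatorname{Dom}\mathfrak e$, on which $\mathfrak e$ agrees with the Friedrichs form. We have shown that it contains all bounded elements of $\operatorname{Dom}\mathfrak e$, and these are dense in any Dirichlet space. Hence $\mathfrak e$ is the Friedrichs form. ∎
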